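\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{theorem}
\theoremstyle{change}
\newtheorem{definition}{Definition:}[section]
\newtheorem{proposition}[definition]{Proposition:}
\newtheorem{theorem}[definition]{Theorem:}
\newtheorem{lemma}[definition]{Lemma:}
\newtheorem{corollary}[definition]{Corollary:}
{\theorembodyfont{\rmfamily}\newtheorem{remark}[definition]{Remark:}}
{\theorembodyfont{\rmfamily}\newtheorem{example}[definition]{Example:}}
\newenvironment{proof}{{\bf Proof:}}{\qquad\hspace*{\fill}$\Box$}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
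\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Compactness and unique ergodicity of minimal homogeneous flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a minimal affine transformation or flow on a homogeneous space of a locally compact group is either the translation of $\Z$ or $\R$, or a uniquely ergodic system on a compact space. No invariant volume is assumed. We also construct a minimal action of an abelian group, on the quotient of a locally compact group by a cocompact lattice, which is not uniquely ergodic.
\end{abstract}

\section{Introduction}

Flows on homogeneous spaces turn many questions of number theory into questions about the density and the distribution of orbits. In the basic examples the two properties come together. A minimal translation of a torus is uniquely ergodic, and the same holds for nilflows \cite{AGH,Parry} and for the horocycle flow of a compact surface \cite{Fu73}. For general dynamical systems this fails \cite{Fu61}, and in 1972 Furstenberg asked whether every minimal action of a subgroup on a homogeneous space is uniquely ergodic. Mozes and Weiss \cite{MW} gave a positive answer for algebraic subgroups acting on the quotient of a real semisimple group by a lattice.

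A second question is which spaces carry a minimal flow at all. If all forward orbits are dense, the space is compact \cite{Go}. If only the full orbits are dense, it need not be \cite{Da}. Among the first obstructions were those of Hedlund for horocycle flows \cite{He} and of Besicovitch for cylinder transformations \cite{Be}.

For a single transformation or flow, the known answers to these two questions mainly concern two kinds of homogeneous spaces. The first are the quotients of connected Lie groups that have a finite invariant volume (see \cite{Ma} and the accounts in \cite{KSS,St}). The second are the groups themselves, where the subject goes back to a problem of Halmos (see \cite{Ao,DK,HP}). To our knowledge the general case was open. The purpose of this paper is to settle it for all closed subgroups of all locally compact groups.

Let $G$ be a locally compact group, $H\subset G$ a closed subgroup and $X=G/H$. Let $\I$ be $\Z$ or $\R$. A continuous action $\{f_t\}_{t\in\I}$ on $X$ is an {\it affine flow} if there is a continuous action $\{\varphi_t\}_{t\in\I}$ by automorphisms of $G$ such that
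\[
f_t(ax)=\varphi_t(a)f_t(x)\qquad\mbox{for all }t\in\I,\ a\in G,\ x\in X.
\]
Left translations and automorphisms preserving $H$ are special cases. The flow is {\it minimal} if every full orbit is dense.

\begin{theorem}
\label{A}
If $X$ carries a minimal affine flow, then either $X$ is compact or the flow is conjugate to the translation action of $\I$ on itself.
\end{theorem}

\begin{theorem}
\label{B}
Every minimal affine flow on a compact space $G/H$ is uniquely ergodic.
\end{theorem}

We treat Lie groups first. The main tool is the Jordan decomposition, together with the principle that recurrent points are fixed by its hyperbolic and unipotent parts. This principle appears in \cite{FPS} for flag manifolds and in \cite{ADJ} for flows of automorphisms. Applying it to the isotropy algebras, we show that a minimal flow has no hyperbolic part. We then prove compactness for semisimple groups and lift it through abelian normal subgroups. A noncompact fiber at one of these stages is an affine space or a copy of $\Z$, and in both cases we are led to a cylinder flow of Besicovitch. Unique ergodicity then follows from Ratner's theorem. For a general $G$, we show that minimality forces the flow to be approximated by flows on quotients of Lie groups.

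The restriction to $\Z$ and $\R$ in Theorem \ref{B} cannot be dropped, even for abelian groups.

\begin{theorem}
\label{C}
There are a second countable locally compact group $G$, a cocompact lattice $\Gamma\subset G$ and a discrete abelian subgroup of $G$ whose action on $G/\Gamma$ is minimal and not uniquely ergodic.
\end{theorem}

So, for locally compact groups, the answer to Furstenberg's question is positive for transformations and flows, and negative in general. The group in Theorem \ref{C} is not a Lie group. We do not decide the question for arbitrary subgroups of connected Lie groups.

Section 2 collects lemmas on minimal flows, linear flows, cocycles and homogeneous spaces. Section 3 deals with Lie groups. Section 4 contains the reduction to Lie groups and the proofs of Theorems \ref{A} and \ref{B}. Theorem \ref{C} is proved in Section 5.

\subsection*{Notations}
All spaces and groups are Hausdorff, and Lie groups may be disconnected. We write $e$ for the identity of $G$, $G_0$ for its identity component and $\cl$ for closure. If $G$ is a Lie group with Lie algebra $\fg$, then $\fh_x\subset\fg$ is the Lie algebra of the stabilizer of $x\in X$. Intervals of time are intersected with $\I$.

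\section{Preliminaries}

Consider a flow $\{f_t\}_{t\in\I}$ on a locally compact space $X$. The {\it limit set} of $x$ is the closed invariant set
$$\bigcap_{r>0}\cl\{f_t(x);\;|t|\geq r\}.$$
The orbit of $x$ is {\it proper} if this set is empty, which means that $t\mapsto f_t(x)$ is a proper map. The point $x$ is {\it recurrent} if it belongs to its limit set. The following facts are standard, and the second is essentially in \cite{Go}.

\begin{lemma}
\label{minimal}
For a minimal flow the following statements hold.
\begin{enumerate}
\item If the orbit of $x$ is proper, then $t\mapsto f_t(x)$ is a homeomorphism from $\I$ onto $X$. If no orbit is proper, every point is recurrent.
\item If $X$ is compact, every positive semi-orbit is dense. If $X$ is not compact, every compact set is missed by some negative semi-orbit.
\item If $\I=\Z$ and $X$ is connected, then $f_k$ is minimal for each $k\geq1$.
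\end{enumerate}
\end{lemma}

\begin{proof}
1. A proper orbit is closed and not periodic. A nonempty limit set equals $X$.

2. In the compact case the $\omega$-limit set of a point is nonempty, so it equals $X$. Suppose now that every negative semi-orbit meets a compact set $C$, and take a relatively compact open set $O\supset C$. By compactness there is $\tau$ such that each point of $\cl(O)$ visits $O$ at some time in $[-\tau,-1]$. The negative semi-orbit of a point of $O$ therefore stays in the compact set $f_{[-\tau,0]}(\cl(O))$. Its $\alpha$-limit set is nonempty, compact and invariant, so $X$ is compact.

3. Let $Y$ be the closure of an orbit of $f_k$. The set $\bigcup_{i=0}^{k-1}f_i(\partial Y)$ is closed, invariant and nowhere dense, and hence empty. So $Y$ is open and closed, and $Y=X$.
\end{proof}

\subsection{Linear flows and real cocycles}

Let $\{D_t\}_{t\in\I}$ be a linear flow on a finite dimensional real vector space. Its {\it Jordan decomposition} is the product of commuting flows
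$$D_t=E_tA_tU_t,$$
where $E_t$ is bounded, $A_t$ is diagonalizable with positive eigenvalues and $U_t$ is unipotent. These are the {\it elliptic}, {\it hyperbolic} and {\it unipotent} parts. They preserve the invariant subspaces of $D_t$ and pass to quotients. If $D_t$ acts by automorphisms of a Lie algebra, so do its three parts. We denote by $T$ the compact abelian group $\cl\{E_t;\;t\in\I\}$.

The next lemma is contained in \cite{FPS}. We recall the short argument.

\begin{lemma}
\label{jordan}
A subspace that is recurrent for the flow induced by $D_t$ on the Grassmannian is invariant under $A_t$ and $U_t$.
\end{lemma}

\begin{proof}
By passing to an exterior power we may assume that the subspace is a line $[w]$. Reversing time if necessary, take $t_k\to+\infty$ with $D_{t_k}[w]\to[w]$ and $E_{t_k}\to E\in T$. Write $U_t=\rme^{tN}$. Let $w'$ be the nonzero component of $w$ with the largest eigenvalue of $A_1$, and let $j$ be maximal with $N^jw'\neq0$. Then $A_tU_t[w]\to[N^jw']$, a line fixed by $A_t$ and $U_t$. Since $E$ commutes with both, $[w]=E[N^jw']$ is fixed too.
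\end{proof}

\medskip

A {\it cocycle} over a flow $\{f_t\}$ on $Y$ is a continuous function $c:\I\times Y\to\R$ with $c(t+s,y)=c(s,y)+c(t,f_s(y))$. We need Besicovitch's argument \cite{Be} in the following form.

\begin{lemma}
\label{cocycle}
Let $Y$ be compact. Suppose that $(c(t_k,y))_k$ is bounded for some $y\in Y$ and some sequence with $|t_k|\to\infty$. Then there is $y'\in Y$ for which $c(\cdot,y')$ is bounded above or bounded below on $\I$.
\end{lemma}

\begin{proof}
We may assume that $t_k\to+\infty$. If $c(\cdot,y)$ is bounded for $t\geq0$, any $\omega$-limit point of $y$ will do. Otherwise, changing the sign of $c$ if necessary, it is unbounded above for $t\geq0$. Let $s_k$ be a point where it attains its maximum on $[0,t_k]$. These maxima tend to infinity, while the values at $0$ and $t_k$ are bounded. As $c$ is bounded on $[0,1]\times Y$, both $s_k$ and $t_k-s_k$ tend to infinity. Any cluster point $y'$ of $f_{s_k}(y)$ then satisfies $c(t,y')\leq0$ for all $t\in\I$.
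\end{proof}

\subsection{Homogeneous spaces}

\begin{remark}
\label{translation}
An affine flow extends the action of $G$ on $X$ to an action of $G\rtimes_\varphi\I$, and $X$ is a coset space of this larger group. We may therefore assume that
$$f_t(x)=g_tx,$$
where $t\mapsto g_t$ is a continuous homomorphism from $\I$ to $G$. We do so from now on. Then $G/H'$ is a factor of $X$ for every closed subgroup $H'\supset H$. Minimality and the recurrence of all points pass to factors. If the flow is minimal, any open subgroup containing $\{g_t\}$ is transitive on $X$, because its orbits are open, closed and invariant.
\end{remark}

The following alternative describes the fibers that we shall meet. It can be seen as a version, for noncentral $V$, of Schreiber's theorem on approximate subgroups of vector spaces \cite{Sc}. We write $V$ additively and put $a\cdot v=ava^{-1}$.

\begin{lemma}
\label{fiber}
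Let $L$ be a locally compact group and $V\cong\R^n$ a closed normal subgroup. Let $H\subset L$ be a closed subgroup that acts irreducibly on $V$ and such that $VH$ is dense in $L$. Then either $L/H$ is compact, or $v\mapsto vH$ is a homeomorphism from $V$ onto $L/H$.
\end{lemma}

\begin{proof}
For a compact set $C\subset L$ put $\Lambda(C)=V\cap CH$, a closed subset of $V$. Below, $\Omega$ is a compact symmetric neighborhood of $e$. Since $VH$ is dense and $V$ is normal, the $V$-translates of the interior of $\Omega H/H$ cover $L/H$. Finitely many of them cover $CH/H$, and so
\begin{equation}
\label{close}
\Lambda(C)\mbox{ lies within bounded distance of }\Lambda(\Omega).
\end{equation}
Suppose that some $\Lambda(\Omega)$ is bounded. Then $v\mapsto vH$ is proper. Its image is closed and dense, and $V\cap H$ is compact, hence trivial. This gives the second alternative.

Suppose from now on that $\Lambda(\Omega)$ is unbounded. Let $v,w\in\Lambda(\Omega)$, with $v=\omega h$, $\omega\in\Omega$ and $h\in H$. The identities $(\omega w\omega^{-1})v=\omega wh$ and $\omega^{-1}v^{-1}\omega=\omega^{-1}h^{-1}$ give
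\begin{equation}
\label{sum}
v+\omega\cdot w\in\Lambda(\Omega^2)\qquad\mbox{and}\qquad-\omega^{-1}\cdot v\in\Lambda(\Omega).
\end{equation}
Also, $h'\cdot\Lambda(C)\subset\Lambda(h'C)$ for every $h'\in H$.

Let $r_k\to\infty$. After passing to a subsequence, the sets $r_k^{-1}\Lambda(\Omega)$ converge in the sense of Kuratowski to a closed set $\Lambda_\infty$. By (\ref{close}) the limit does not depend on $\Omega$, and it is $H$-invariant. Passing to the limit in (\ref{sum}) and then shrinking $\Omega$, we see that $\Lambda_\infty$ is a subgroup.

Fix $\Omega$ and write $\Lambda=\Lambda(\Omega)$. Applying the previous paragraph with $r_k=|v_k|$, $v_k\in\Lambda$, we obtain $\dist(2v,\Lambda)\leq|v|/2$ for all sufficiently long $v\in\Lambda$. Hence $\Lambda$ meets $\{r\leq|v|\leq3r\}$ for every large $r$, and no limit $\Lambda_\infty$ is discrete. The identity component of $\Lambda_\infty$ is then a nonzero $H$-invariant subspace, so $\Lambda_\infty=V$. Since $(r_k)$ was arbitrary,
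\begin{equation}
\label{sublinear}
\dist(x,\Lambda)=o(|x|)\qquad\mbox{as }|x|\to\infty.
\end{equation}

Now let $x\in V$ and let $v\in\Lambda$ be a nearest point, at distance $d$, with $v\in\omega H$ and $\omega\in\Omega$. Let $w\in\Lambda$ be nearest to $\omega^{-1}\cdot(x-v)$. By (\ref{sublinear}) and the compactness of $\Omega$ we have $|x-v-\omega\cdot w|=o(d)$, uniformly in $x$. By (\ref{close}) and (\ref{sum}), the point $v+\omega\cdot w$ is within a fixed distance of $\Lambda$. Therefore $d\leq o(d)+O(1)$, so $d$ is bounded independently of $x$. It follows that $VH\subset B\Omega H$ for some closed ball $B\subset V$. As $VH$ is dense, $L/H$ is compact.
\end{proof}

\section{Minimal flows on quotients of Lie groups}

In this section $G$ is a Lie group and $\{g_t\}_{t\in\I}$ is a minimal flow on $X=G/H$ without proper orbits. By Lemma \ref{minimal} every point is recurrent. We write $\Ad(g_t)=E_tA_tU_t$ for the Jordan decomposition on $\fg$.

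We begin with the hyperbolic part. The nested intervals in the proof follow the usual construction of nondense orbits (compare \cite{Kl}).

\begin{proposition}
\label{hyperbolic}
If $G$ acts effectively on $X$, then $A_t=\id$ for all $t$.
\end{proposition}

\begin{proof}
Let $\fg^+$ be the sum of the eigenspaces of $A_1$ with eigenvalue greater than $1$. Since we can reverse time, it is enough to derive a contradiction from $\fg^+\neq0$. The set of points $y$ with $\fg^+\subset\fh_y$ is closed and invariant. It is not all of $X$, as the action is effective. So it is empty.

\medskip
{\bf Step 1:} The isotropy algebras.

The map $y\mapsto\fh_y$ is continuous and equivariant. By Lemma \ref{jordan}, each $\fh_y$ is invariant under $A_t$ and $U_t$, and therefore $\fh_{g_ty}=E_t\fh_y$. For $w\in\fg^+$ we get
$$\fh_{\exp(w)y}=A_{-t}\rme^{\ad(w)}\fh_y=\rme^{\ad(A_{-t}w)}\fh_y\longrightarrow\fh_y\qquad\mbox{as }t\to+\infty.$$
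Thus the isotropy algebra is constant along the curve $s\mapsto\exp(sw)y$. The vector field on $X$ induced by any $w'\in\fh_y$ vanishes on this curve, and so
\begin{equation}
\label{curve}
\exp(s(w+w'))y=\exp(sw)y,\qquad s\in\R.
\end{equation}

Fix a $T$-invariant inner product on $\fg$ for which the eigenspaces of $A_1$ are orthogonal, and consider the closed set
$$P=\{(y,w)\in X\times\fg^+;\;|w|=1,\ w\perp\fh_y\}.$$

\medskip
{\bf Step 2:} The set to be avoided.

Fix $z\in X$. If $\I=\Z$, put $\delta=1$ and $Z=\{z\}$. If $\I=\R$, put $Z=g_{[0,\delta]}z$ for a small $\delta>0$. There is $\rho\in(0,1]$ such that
\begin{equation}
\label{separated}
(y,w)\in P,\ \ y\in Z,\ \ 0<|s|\leq\rho\quad\Longrightarrow\quad\exp(sw)y\notin Z.
\end{equation}
For $\I=\Z$ this holds because $w\mapsto\exp(w)z$ is injective near $0$ in $\fh_z^\perp$. For $\I=\R$, the generator of $g_t$ is fixed by $A_1$, and it lies in no $\fh_y$ because the flow has no fixed point. Since $\fh_y$ is $A_1$-invariant, the map $(w,\tau)\mapsto g_{-\tau}\exp(w)y$ on $(\fg^+\cap\fh_y^\perp)\times\R$ is an immersion at the origin. It is therefore injective on a ball whose radius is uniform for $y$ near $z$. This gives (\ref{separated}) when $\delta$ and $\rho$ are small.

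\medskip
{\bf Step 3:} A nondense orbit.

Let $B$ be the closed unit ball of $\fg$ and $C$ a compact neighborhood of $z$. If $X$ is not compact, use Lemma \ref{minimal} to choose $x$ whose negative semi-orbit misses $\exp(B)C$. If $X$ is compact, take any $x$.

Since $\fg^+\not\subset\fh_x$ and $U_t$ is unipotent, there are $\lambda>0$ and $v$ with $(x,v)\in P$, $A_tv=\rme^{\lambda t}v$ and $U_tv\in v+\fh_x$. Put $x_s=\exp(sv)x$. By Step 1 we have $(g_tx_s,E_tv)\in P$, and (\ref{curve}) gives
\begin{equation}
\label{expansion}
g_tx_{s'}=\exp\left((s'-s)\rme^{\lambda t}E_tv\right)g_tx_s.
\end{equation}

Let $q=\rme^{\lambda\delta}$, choose $m$ with $q^m>2m+1$, and put $l_k=\rho q^{-(k+1)m}$. By (\ref{separated}) and compactness, there is an open set $O\supset Z$ such that
$$(y,w)\in P,\ \ y\in O,\ \ \exp(sw)y\in O,\ \ |s|\leq\rho\quad\Longrightarrow\quad|s|<\rho q^{-2m}.$$
We construct nested closed intervals $I_k$ of length $l_k$, starting with $I_0=[0,l_0]$, so that $g_{n\delta}x_s\notin O$ for $s\in I_k$ and $0\leq n<km$.

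Suppose that $I_k$ is given and let $km\leq n<(k+1)m$. Since $q^nl_k\leq\rho$, equation (\ref{expansion}) shows that $\{s\in I_k;\;g_{n\delta}x_s\in O\}$ has diameter at most $\rho q^{-2m-n}\leq l_{k+1}$. So we have to remove from $I_k$ at most $m$ intervals of length $l_{k+1}$. As $l_k>(2m+1)l_{k+1}$, what remains contains a closed interval $I_{k+1}$ of length $l_{k+1}$.

Take $s\in\bigcap_kI_k$. Then $g_{n\delta}x_s\notin O$ for all $n\geq0$, and by the choice of $Z$ the positive semi-orbit of $x_s$ misses a neighborhood of $z$. If $X$ is compact, this contradicts Lemma \ref{minimal}. If not, (\ref{expansion}) gives $g_tx\in\exp(B)g_tx_s$ for $t\leq0$, so the negative semi-orbit of $x_s$ misses $C$. Then the full orbit of $x_s$ is not dense, a contradiction.
\end{proof}

\medskip

For semisimple groups we use a horoball that misses an orbit of $H$, as in the classical case of horocycle flows.

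\begin{proposition}
\label{semisimple}
If $G$ is connected and semisimple with trivial center, and $A_t=\id$, then $X$ is compact.
\end{proposition}

\begin{proof}
Identify $G$ with $\Ad(G)=\mathrm{Aut}(\fg)_0$. Then $g_t=E_tU_t$ with both factors in $G$. Let $K\supset T$ be a maximal compact subgroup, and let $o$ be the base point of the symmetric space $G/K$, with distance $d$. The function
$$R(aH)=d(a^{-1}o,Ho)$$
is continuous and proper on $X$.

Suppose that $X$ is not compact. Then there are points $p_k\in G/K$ with $d(p_k,Ho)\to\infty$. After translating by $H$, we may assume that $o$ is a point of $Ho$ nearest to $p_k$. A subsequence of the segments $[o,p_k]$ converges to a geodesic ray $\gamma$ with $d(\gamma(r),Ho)=r$ for all $r\geq0$. Its Busemann function $b(p)=\lim_{r\to\infty}(d(p,\gamma(r))-r)$ is $1$-Lipschitz and nonnegative on $Ho$. Hence $d(p,Ho)\geq-b(p)$ for all $p$.

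Choose an Iwasawa decomposition for which $\gamma(r)=\exp(r\xi)o$ with $\xi$ in the closed positive chamber, and let $N$ be its unipotent factor. Then $b$ is $N$-invariant and $b(\exp(r\xi)p)=b(p)-r$. The unipotent group $\{U_t\}$ is conjugate into $N$, say $a^{-1}U_ta\in N$. Replacing $a$ by $a\exp(-r\xi)$ with $r$ large keeps this property and gives $b(a^{-1}o)\leq-1$. Therefore
$$R(g_taH)=d(a^{-1}U_{-t}o,Ho)\geq-b\left((a^{-1}U_{-t}a)a^{-1}o\right)\geq1\qquad\mbox{for all }t\in\I.$$
This orbit misses the nonempty open set $\{R<1\}$, a contradiction.
\end{proof}

\begin{proposition}
\label{abelian}
Assume that $A_t=\id$. Let $V\subset G$ be a closed normal vector subgroup or a central cyclic subgroup. If $G/\cl(VH)$ is compact, so is $X$.
\end{proposition}

\begin{proof}
We consider the two kinds of subgroups in turn.

\medskip
{\bf Case 1:} $V$ is a vector group.

Identify $V$ with its Lie algebra. Let $0=W_0\subset\cdots\subset W_r=V$ be a composition series of the $H$-module $V$. Each $W_i$ is normal in $\cl(VH)$. Put $H_i=\cl(W_iH)$. If $X$ is not compact, there is $i$ such that $Y=G/H_{i+1}$ is compact and $X'=G/H_i$ is not. Write $W=W_i$ and $W'=W_{i+1}$. By Lemma \ref{fiber}, applied to $H_{i+1}/W$, the fiber $H_{i+1}/H_i$ is an affine space over $W'/W$.

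Thus $\pi:X'\to Y$ is an affine bundle. Its fiber over $y=aH_{i+1}$ is an affine space over $W'_y/W_y$, where $W'_y=\Ad(a)W'$ and $W_y=\Ad(a)W$ act by left translation. Using a partition of unity, choose a continuous section $\sigma:Y\to X'$.

By Lemma \ref{jordan}, all the subspaces $W_y$ and $W'_y$ are $U_t$-invariant. Hence $W_{g_ty}=E_tW_y$ and $W'_{g_ty}=E_tW'_y$. Moreover, there is a nonzero linear form $\ell$ on $W'/W$ with $\ell\circ U_t=\ell$ for all $t$. Define
$$\widehat Y=\{(y,k)\in Y\times T;\;W_y=kW,\ W'_y=kW'\},$$
$$\widehat X=\{(x,k)\in X'\times T;\;(\pi(x),k)\in\widehat Y\}.$$
These sets are nonempty, closed and invariant under the flow $(g_t,E_t)$, and $\widehat Y$ is compact. Consider the continuous function
$$\beta:\widehat X\to\R,\qquad\beta(x,k)=\ell\left(k^{-1}(x-\sigma(\pi(x)))\right).$$
Replacing $x$ by $vx$ with $v\in W'_{\pi(x)}$ adds $\ell(k^{-1}v)$ to $\beta(x,k)$. It adds
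$$\ell\left(k^{-1}E_t^{-1}\Ad(g_t)v\right)=\ell(U_tk^{-1}v)=\ell(k^{-1}v)$$
to $\beta(g_tx,E_tk)$. Consequently
$$c\left(t,(\pi(x),k)\right)=\beta(g_tx,E_tk)-\beta(x,k)$$
is a well defined cocycle over $\widehat Y$.

The function $\beta$ is bounded over compact subsets of $X'$, and all points of $X'$ are recurrent. So Lemma \ref{cocycle} applies. Changing the sign of $\ell$ if necessary, we obtain $(y,k)\in\widehat Y$ with $c(\cdot,(y,k))$ bounded above. Let $O\subset X'$ be a nonempty, relatively compact open set, and let $|\beta|\leq M$ over $O$. As $\beta(\cdot,k)$ takes all real values on $\pi^{-1}(y)$, we can choose $x\in\pi^{-1}(y)$ with $\beta(g_tx,E_tk)<-M$ for all $t$. The orbit of $x$ misses $O$, which contradicts the minimality of $X'$.

\medskip
{\bf Case 2:} $V$ is generated by a central element $z$.

Here $H$ is normal in $L=\cl(VH)$, and $z$ generates a dense subgroup of the locally compact group $L/H$. By Weil's lemma on monothetic groups, $L/H$ is compact or is discrete and infinite cyclic. In the first case $X$ is compact.

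In the second case $X\to Y=G/L$ is a covering whose deck group is generated by $z$. A partition of unity gives a continuous $\beta:X\to\R$ with $\beta(zx)=\beta(x)+1$. Then $\beta(g_tx)-\beta(x)$ defines a cocycle over $Y$, and $\beta$ is unbounded in both directions on each fiber. The last paragraph of Case 1 again yields a nondense orbit.
\end{proof}

\begin{theorem}
\label{compact}
The space $X$ is compact.
\end{theorem}

\begin{proof}
Dividing by the kernel of the action, we may assume that $A_t=\id$ by Proposition \ref{hyperbolic}. The components of $X$ are the orbits of $G_0$. They are open, and the flow permutes them transitively. By recurrence there are finitely many. Passing to a power of $g_1$ if $\I=\Z$, we may assume that $X$ is connected. By Remark \ref{translation} we may also assume that $G$ is generated by $G_0$ and $\{g_t\}$.

For a closed normal subgroup $V$, these three assumptions are inherited by the action of $G/V$ on $G/\cl(VH)$. We prove compactness under them by induction on $\dim G$.

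\medskip
{\bf Case 1:} The radical of $G_0$ is nontrivial.

The closure of the last nontrivial term of its derived series is a connected abelian normal subgroup of $G$. Let $V$ be its maximal torus if this torus is nontrivial, and the whole subgroup otherwise. By induction $G/\cl(VH)$ is compact. If $V$ is a torus, it follows at once that $X$ is compact. Otherwise $V$ is a vector group and Proposition \ref{abelian} applies.

\medskip
{\bf Case 2:} $G_0$ is semisimple or trivial.

If $\I=\R$, then $G=G_0$. If $\I=\Z$, some power of $g_1$ acts on $G_0$ by an inner automorphism, and by Lemma \ref{minimal} we may replace $g_1$ by this power. In both cases $G=G_0Z(G)$, the center $Z(G)$ is finitely generated, and $G/Z(G)=\Ad(G_0)$. Let $z_1,\ldots,z_r$ generate $Z(G)$ and put $H_i=\cl(\langle z_1,\ldots,z_i\rangle H)$. Proposition \ref{semisimple} shows that $G/H_r$ is compact. Proposition \ref{abelian} then gives the compactness of $G/H_{r-1},\ldots,G/H_1$ and $X$ in turn.
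\end{proof}

\medskip

For unique ergodicity we use Ratner's measure classification \cite{Ra}, in the version for arbitrary closed stabilizers and disconnected groups given in \cite{Sh,Wi}.

\begin{theorem}
\label{ratner}
Let $G^*$ be a second countable Lie group, $H^*$ a closed subgroup, and $\{u_t\}_{t\in\I}$ a cyclic or one-parameter group of $\Ad$-unipotent elements. Every ergodic $u_t$-invariant probability measure on $G^*/H^*$ is invariant under a closed subgroup of $G^*$ and is supported on a single closed orbit of that subgroup.
\end{theorem}

The elliptic part is removed by adjoining $T$ to the group, a device used by Starkov for quasi-unipotent flows (see \cite{St}).

\begin{theorem}
\label{unique}
The flow on $X$ is uniquely ergodic.
\end{theorem}

\begin{proof}
Again we may assume that $A_t=\id$. Let $\widetilde G_0$ be the universal cover of $G_0$. The flow $\Ad(g_t)$ and the group $T$ act on it by commuting automorphisms. Put
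$$\widetilde G=\widetilde G_0\rtimes\I\qquad\mbox{and}\qquad G^*=\widetilde G_0\rtimes(\I\times T).$$
By Remark \ref{translation}, $\widetilde G$ acts transitively on $X$, with $t\in\I$ acting as $g_t$. Let $H^*\subset\widetilde G$ be the stabilizer of $eH$. Each element of $G^*$ is uniquely a product $ka$ with $k\in T$ and $a\in\widetilde G$. This identifies $G^*/H^*$ with the compact manifold $T\times X$. The elements $u_t=(e,t,E_t^{-1})$ are $\Ad$-unipotent and act by
$$u_t(k,x)=(E_t^{-1}k,\,g_tx).$$

Let $\mu$ be an ergodic invariant probability measure on $X$. The product of the Haar measure of $T$ with $\mu$ is $u_t$-invariant, and it has an ergodic component $\mu^*$ that projects to $\mu$. By Theorem \ref{ratner}, $\mu^*$ is given by a positive smooth density on a compact submanifold $S\subset T\times X$. The projection of $S$ is the support of $\mu$, which is $X$ by minimality.

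By Sard's theorem, $S\to X$ is a submersion at some point. Hence a smooth volume $m$ on $X$ is absolutely continuous with respect to $\mu$ on some nonempty open set. Finitely many images of this set under the flow cover $X$, so $m\ll\mu$ everywhere. Distinct ergodic measures are mutually singular, and therefore there is only one.
\end{proof}

\begin{example}
The group of rotations in $G=\mathrm{SL}(2,\R)$ acts minimally on the projective line. So the space in Theorem \ref{compact} need not carry a $G$-invariant measure. On the noncompact space $G/\mathrm{SL}(2,\Z)$ almost every orbit of the horocycle flow is dense, and every orbit of the upper triangular group is dense. So minimality cannot be weakened to ergodicity, and $\I$ cannot be replaced by an arbitrary solvable group.
\end{example}

\section{Locally compact groups}

We use the Gleason--Yamabe theorem in the following form (see \cite{MZ}). A locally compact group has an open subgroup $U$ with arbitrarily small compact normal subgroups $K$ such that $U/K$ is a Lie group. Also, a locally compact group is a Lie group if and only if it has no small subgroups.

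A given element of $G$ need not normalize such small subgroups, as the shift on an infinite product shows. Minimality excludes this. The intersections of consecutive conjugates used below are familiar from the work of Kitchens and Schmidt on compact groups \cite{KS}.

\begin{proposition}
\label{approximation}
Let the locally compact group $G$ act effectively on $X=G/H$, and let $\{g_t\}_{t\in\I}$ be minimal. Every neighborhood of $e$ contains a compact subgroup $K$ that is normal in an open subgroup $G'\supset\{g_t\}$, with $G'/K$ a Lie group.
\end{proposition}

\begin{proof}
If $\I=\R$, then $\{g_t\}\subset G_0\subset U$ and we take $G'=U$. Let $\I=\Z$ and $g=g_1$.

\medskip
{\bf Step 1:} Choice of a compact subgroup.

Fix a compact normal subgroup $C\subset U$ with $U/C$ a Lie group. Consider the compact subgroups $Q\subset C$ that are normal in $U$ with $U/Q$ a Lie group. They form a family that is closed under finite intersections and has trivial intersection.

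Let $\widehat Q\supset Q$ be the kernel of the action of $C$ on $Q\backslash X$. It belongs to the same family and has the same orbits as $Q$. An element of all the groups $\widehat Q$ acts trivially on $X$, so it is $e$. By compactness the groups $\widehat Q$ become arbitrarily small. We may thus take $Q=\widehat Q$ inside the given neighborhood. Since $U/C$ has no small subgroups, we may also assume that $gQg^{-1}$ and $g^{-1}Qg$ lie in $C$. Put $Q_n=g^nQg^{-n}$.

\medskip
{\bf Step 2:} $\bigcap_{n\geq1}Q_n\subset Q$.

Suppose that $j$ belongs to this intersection but not to $Q$. Then $j\in C$, and $j$ acts nontrivially on the Hausdorff space $Q\backslash X$. So there is a nonempty, relatively compact, $Q$-invariant open set $O\subset X$ with $jO\cap O=\emptyset$. If $X$ is not compact, use Lemma \ref{minimal} to choose $x_0$ whose negative semi-orbit misses $O$. If $X$ is compact, take any $x_0$. For $n\geq1$ define
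$$x_n=\left\{\begin{array}{ll}
x_{n-1}&\mbox{if }g^nx_{n-1}\notin O,\\
g^{-n}jg^nx_{n-1}&\mbox{if }g^nx_{n-1}\in O.
\end{array}\right.$$
Then $g^nx_n\notin O$. For every integer $m<n$ we have $g^{m-n}jg^{n-m}\in Q$, and therefore $g^mx_n\in Qg^mx_{n-1}$. So a correction at time $n$ creates no visit to $O$ at an earlier time.

All the points $x_n$ lie in the compact set $Qx_0$. Let $x$ be a cluster point. Then $g^mx\notin O$ for all $m\geq1$, and for all $m\in\Z$ if $X$ is not compact. In view of Lemma \ref{minimal}, this contradicts minimality.

\medskip
{\bf Step 3:} Conclusion.

The images of $Q_1\cap\cdots\cap Q_N$ in the compact Lie group $C/Q$ decrease with $N$. By Step 2 and compactness their intersection is trivial. As $C/Q$ has no small subgroups, they are trivial for large $N$. The same argument applies to $g^{-1}$. Hence, for some $N$,
$$Q_1\cap\cdots\cap Q_N\subset Q\qquad\mbox{and}\qquad Q_{-N}\cap\cdots\cap Q_{-1}\subset Q.$$
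By conjugation, the intersection of any $N$ consecutive groups $Q_n$ is contained in the preceding one and in the following one. Therefore
$$K:=Q_1\cap\cdots\cap Q_N=\bigcap_{n\in\Z}Q_n.$$

This subgroup of $Q$ is normalized by $g$ and by the open subgroup $U'=\bigcap_{n=1}^Ng^nUg^{-n}$. The group $U'/K$ injects continuously into the product of the Lie groups $g^nUg^{-n}/Q_n$. It has no small subgroups, so it is a Lie group. We take for $G'$ the normalizer of $K$.
\end{proof}

\medskip

The next result contains Theorems \ref{A} and \ref{B}.

\begin{theorem}
A minimal affine flow on a homogeneous space $X$ of a locally compact group is either conjugate to the translation action of $\I$ on itself, or $X$ is compact and the flow is uniquely ergodic.
\end{theorem}

\begin{proof}
By Remark \ref{translation}, and after dividing by the kernel of the action, we may assume that the flow consists of translations and that $G$ acts effectively. If some orbit is proper, Lemma \ref{minimal} gives the first alternative. Suppose that none is.

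Let $K$ and $G'$ be as in Proposition \ref{approximation}. The group $G'$ is transitive on $X$, so $K\backslash X$ is a homogeneous space of the Lie group $G'/K$. The induced flow is minimal and has no proper orbit. By Theorems \ref{compact} and \ref{unique}, $K\backslash X$ is compact and this flow is uniquely ergodic. Since $K$ is compact, so is $X$.

Any two invariant probability measures on $X$ have the same projection to $K\backslash X$. They therefore agree on continuous $K$-invariant functions. As $K$ shrinks, the $K$-averages of a continuous function converge uniformly to it. So the two measures coincide.
\end{proof}

\medskip

For totally disconnected groups, such as algebraic groups over nonarchimedean local fields of any characteristic, we obtain a complete list.

\begin{corollary}
If $G$ is totally disconnected, every minimal affine transformation of $G/H$ is conjugate to the translation of $\Z$ or to an inverse limit of finite cycles.
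\end{corollary}

\begin{proof}
In the proof above the Lie groups $G'/K$ are discrete, so the compact factors $K\backslash X$ are finite cycles. They separate the points of $X$.
\end{proof}

\section{A minimal action that is not uniquely ergodic}

In this section we prove Theorem \ref{C}. The idea is that a parity condition can force an orbit to visit a set while allowing the visits to be very rare. All vector spaces and affine spaces are over $\F_2$. An even number of points of an affine space has a well defined sum in its space of translations.

\begin{lemma}
\label{extension}
Let a finite abelian group $F$ of exponent at most $2$ act affinely on a finite affine space $X$, preserving a probability measure $\mu$, and let $\varepsilon>0$. There are a finite abelian group $S$ of exponent at most $2$, a finite affine space $X'$ with an affine action of $F\times S$, an invariant probability measure $\mu'$ on $X'$, and an $F$-equivariant affine map $\pi:X'\to X$ such that
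\begin{enumerate}
\item $\pi$ maps every $S$-orbit onto $X$;
\item $|\mu'(\pi^{-1}(Y))-\mu(Y)|\leq\varepsilon$ for every $Y\subset X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $F$ is a $2$-group, its linear parts preserve a complete flag $0=V_0\subset\cdots\subset V_r$ in the space of translations of $X$. Let $B$ be a nonzero finite vector space with $r/|B|\leq\varepsilon$, and put $S=B^r$. An {\it $i$-line} is a coset of the $i$-th factor of $S$.

Let $X'$ be the set of maps $\xi:S\to X$ such that, for each $i$ and each $i$-line $D$,
$$\xi(s)-\xi(s')\in V_i\ \mbox{ for all }s,s'\in D,\qquad\mbox{and}\qquad\sum_{s\in D}\xi(s)\in V_i\setminus V_{i-1}.$$
These are affine conditions, because $V_i\setminus V_{i-1}$ is a coset of $V_{i-1}$. They are satisfied by the maps
\begin{equation}
\label{sparse}
\xi(s)=x+\sum_{i:\;s_i=a_i}v_i,\qquad x\in X,\quad a\in S,\quad v_i\in V_i\setminus V_{i-1}.
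\end{equation}
So $X'$ is a nonempty affine space. It is invariant under the action $((f,s)\xi)(s')=f(\xi(s+s'))$ of $F\times S$. Put $\pi(\xi)=\xi(0)$.

1. We must show that every $\xi\in X'$ is surjective. Let $x\in X$ and suppose that $\xi(s)-x\in V_i$, which is automatic for $i=r$. On the $i$-line through $s$, the values of $\xi$ lie in $x+V_i$. Their sum is not in $V_{i-1}$, so they meet both cosets of $V_{i-1}$ in $x+V_i$. Hence $\xi(s')-x\in V_{i-1}$ for some $s'$. After $r$ steps we reach the value $x$.

2. Choose independently $x$ with law $\mu$, $a$ uniformly in $S$, and each $v_i$ uniformly in $V_i\setminus V_{i-1}$. Let $\mu'$ be the law of the map (\ref{sparse}). It is invariant under $F$ and under $S$. Moreover $\xi(0)=x$ unless some $a_i$ is zero, an event of probability at most $r/|B|\leq\varepsilon$.
\end{proof}

\begin{theorem}
There is a minimal affine action of a countable abelian group $F$ on a compact metrizable abelian group $X$ that preserves a probability measure different from the Haar measure. In particular, Theorem \ref{C} holds.
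\end{theorem}

\begin{proof}
Start with $X_0=\F_2$, the trivial group $F_0$ and the Dirac measure $\mu_0$ at $0$. Applying Lemma \ref{extension} with $\varepsilon=2^{-n-3}$ at stage $n$, we obtain spaces $X_{n+1}$, groups $F_{n+1}=F_n\times S_n$, measures $\mu_{n+1}$ and surjective $F_n$-equivariant affine maps $X_{n+1}\to X_n$.

Let $X=\varprojlim X_n$ and $F=\bigcup_nF_n$. After the choice of an origin $o$, the space $X$ is a compact metrizable abelian group on which $F$ acts by continuous affine maps. By item 1 of the lemma, every $F$-orbit projects onto every $X_n$. So the action is minimal.

Lift $\mu_n$ to an $F_n$-invariant measure on $X$ by making it uniform on the fibers of $X\to X_n$, and let $\mu$ be a weak limit point of these lifts. Then $\mu$ is $F$-invariant. The preimage of $0\in X_0$ is open and closed. By item 2 of the lemma, its $\mu$-measure is at least $1-\sum_{n\geq0}2^{-n-3}=3/4$. Its Haar measure is $1/2$, and the Haar measure is invariant as well.

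Finally, let $G=X\rtimes F$, where the discrete group $F$ acts through its linear parts. Then $\Gamma=\{o\}\times F$ is a cocompact lattice and $G/\Gamma=X$. The discrete abelian subgroup $\{(f(o),f);\;f\in F\}$ acts on $G/\Gamma$ by the affine action just constructed.
\end{proof}

\end{document}
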